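\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}

\def\th{\theta}
\def\om{\omega}
\def\si{\sigma}
\def\ka{\kappa}
\def\R{\mathbb R}
\def\cL{\mathcal L}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cK{\mathcal K}
\def\cT{\mathcal T}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\ash}{arsinh}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Exponential growth for an equation of quasi-geostrophic type]
{Exponential gradient growth and the exact regularity threshold for an equation of quasi-geostrophic type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We exhibit an unforced incompressible active scalar equation on the $2D$ torus for which the method of moduli of continuity is sharp. Its velocity is given by a smooth odd multiplier of degree zero, close to the quasi-geostrophic one outside a thin cone. With critical dissipation, the largest possible amplification of the gradient is exponential in the amplitude of the data. With weaker dissipation $P(\Lambda)$, all smooth solutions are global if and only if $\int^\infty P(\zeta)\zeta^{-2}\,d\zeta=\infty$.
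\end{abstract}
\maketitle

\section{Introduction and main results}

Kiselev, Nazarov and Volberg \cite{KNV} and, independently, Caffarelli and Vasseur \cite{CV} proved global regularity for the critical dissipative surface quasi-geostrophic (SQG) equation. Both proofs use only that the velocity is a divergence free singular integral of the scalar. Two questions were left open in \cite{KNV}: how large the gradient can really become, and what happens when the dissipation is weakened. In this paper we answer both for the equation
\begin{equation}\label{eq}
\left\{
\begin{aligned}
&\th_t+u\cdot\nabla\th+\cL\th=0,\\
&u=\nabla^\perp(\Lambda^{-1}-3\Lambda_N^{-1})\th,
\end{aligned}
\right.
\end{equation}
where $\th$ is $2\pi$-periodic on $\R^2$, $\nabla^\perp=(\partial_y,-\partial_x)$, $\Lambda_N=(-\partial_x^2-N^2\partial_y^2)^{1/2}$, $\Lambda=\Lambda_1$, and $N$ is a large fixed number. Without the term $3\Lambda_N^{-1}$ this is the SQG equation. The symbol of $3\nabla^\perp\Lambda_N^{-1}$ is bounded by $3$, and by $3N^{-1/2}$ outside the cone $|\xi_2|\le N^{-1/2}|\xi|$. The dissipation is
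\[
\cL=P(\Lambda),\qquad P(\zeta)=\int_{(0,1]}\zeta^s\,d\mu(s),
\]
with a finite measure $\mu\ge0$. This covers $\cL=0$, the powers $(-\Delta)^\alpha$ with $0<\alpha\le\frac12$, and symbols growing like $\zeta/\log^a\zeta$ (take $d\mu=(1-s)^{a-1}ds$). We put
\[
I(G)=\int_1^G\frac{P(\zeta)}{\zeta^2}\,d\zeta .
\]

For critical SQG, the gradient bound in \cite{KNV} is doubly exponential in $\|\th(0)\|_\infty$. Choi \cite{Ch} reduced it to $\exp(C\|\th(0)\|_\infty^\gamma)$ for every $\gamma>1$. Dabkowski, Kiselev, Silvestre and Vicol \cite{DKSV} proved global regularity for the SQG and Burgers equations when $I(\infty)=\infty$, and showed that this condition is necessary for Burgers. The Burgers singularity is a shock, made by compression, so one might hope that every incompressible equation of this type does better.

The earlier counterexamples concern other settings. Those of Silvestre, Vicol and Zlato\v s \cite{SVZ} have a prescribed drift. Inviscid blow-up is known for SQG-type models whose velocity law is not a convolution \cite{T} or has a singular symbol \cite{CCW}, for generalized SQG equations in the presence of a boundary \cite{KRYZ,Z}, and, following \cite{CM}, for the porous medium equation, whose multiplier is even \cite{D,Zh}.

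Our main result is the following lower bound.

\begin{thm}\label{t1}
For every sufficiently large $N$ there are a smooth periodic function $\th_0$ with $\|\th_0\|_\infty=1$ and a constant $c>0$ with the following property. Let $\mu$, $M>0$ and $G\ge1$ be arbitrary. If the solution of \eqref{eq} with initial data $M\th_0$ is smooth on $[0,1/M]$ and satisfies $\|\nabla\th\|_\infty\le MG$ there, then
\[
P(1)+I(G)\ge cM .
\]
\end{thm}

It matches what the moduli of continuity give from above.

\begin{thm}\label{t2}
Let $N$ and $\th_0$ be as in Theorem \ref{t1}.

{\rm(a)} If $\cL=\Lambda$, every smooth periodic solution is global and
\[
\sup_t\|\nabla\th(t)\|_\infty\le C\|\nabla\th(0)\|_\infty\exp\{C\|\th(0)\|_\infty\},
\]
while the solutions with $\th(0)=M\th_0$, $M>0$, satisfy
\[
\sup_t\|\nabla\th(t)\|_\infty\ge c\|\nabla\th(0)\|_\infty\exp\{c\|\th(0)\|_\infty\}.
\]

{\rm(b)} If $I(\infty)=\infty$, every smooth periodic solution is global. If $I(\infty)<\infty$, the solution with data $M\th_0$ blows up by time $1/M$ for all large $M$.
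\end{thm}

In particular, there is blow-up for every $\alpha<\frac12$, and already for $P(\zeta)\asymp\zeta/\log^a\zeta$ with any $a>1$. The lower bound and the blow-up in Theorem \ref{t2} follow at once from Theorem \ref{t1}. The positive statements are an adaptation of \cite{KNV,DKSV} and are proved in the appendix. We use freely the standard facts that smooth solutions exist locally, are unique, and continue as long as the gradient stays bounded.

We do not settle the two questions for the SQG velocity law itself. The theorems show that no argument valid for all divergence free singular integrals, even for all odd ones, can improve on the exponential bound or on the condition $I(\infty)=\infty$.

The idea of the proof is to compare $\th$ with the cross $\sgn(xy)$, familiar from the work of Bahouri and Chemin \cite{BC} and of Kiselev and \v Sver\'ak \cite{KS}. Our velocity law makes the flow of the cross run away from the origin along \emph{both} axes. Fluid in which $|\th|$ is not close to $1$ is then washed away from the origin, one dyadic scale after another, in a time proportional to the scale. We never need to know what this fluid looks like; we only keep track of its mass.

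\section{The cross and the deficit}

We write $z=(x,y)$, $r=|z|$, $\br z=\br{x,y}=(1+r^2)^{1/2}$, $Q=\{x>0,\,y>0\}$ and $\si=x/y$. For $n\in\{1,N\}$ let
\[
k_n(x,y)=\frac1{4\sqrt{n^2x^2+y^2}},\qquad K=\nabla^\perp(k_1-3k_N),\qquad Tf=\text{p.v.}\,K*f .
\]
Convolution with $k_n$ is $\frac\pi2\Lambda_n^{-1}$. Replace $\th$ by $M^{-1}\th(z,\frac{\pi t}{2M})$ and $\mu$ by $\frac\pi{2M}\mu$. Then $u=T\th$, and Theorem \ref{t1} reduces to finding $\th_0$ and $c_0>0$ for which the assumptions
\begin{equation}\label{ass}
\th\text{ is smooth and }\|\nabla\th\|_\infty\le G\text{ on }[0,\tfrac12],\qquad P(1)+I(G)\le c_0
\end{equation}
lead to a contradiction.

We take $\th_0$ odd in $x$ and in $y$, with $0\le\th_0\le1$ on $[0,\pi]^2$ and $\th_0=1$ on $[h_0,\pi-h_0]^2$, where $h_0$ is small. Both symmetries are preserved. On functions with these symmetries, $\cL$ acts as a mixture of powers of the Dirichlet Laplacian of $[0,\pi]^2$. By the maximum principle, $0\le\th\le1$ on this square for all times. We call
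\[
d=1-\th\qquad\text{on }Q
\]
the \emph{deficit}. Thus $0\le d\le2$ on $Q$, and $d\le1$ on the square.

The function $\th(\ell z,\ell t)$ solves the same equation with the measure $\ell^{1-s}d\mu(s)$. Its total mass $\nu(\ell)=\ell P(1/\ell)$ is nondecreasing in $\ell$, and $\int_r^1\nu(\ell)\frac{d\ell}\ell=I(1/r)$. Also,
\[
\cL f(z)=\int (f(z)-f(z'))J(z-z')\,dz',\qquad J(h)=\int c_s|h|^{-2-s}d\mu(s),\qquad 0<c_s\le Cs .
\]

For a bounded function $b$ on $Q$, let $v[b]$ be $T$ applied to the extension of $b$ that is odd in both variables. This extension is even in $z$, and
\begin{equation}\label{tail}
|K(z-z')+K(z+z')|\le C|z||z'|^{-3}\qquad(|z'|\ge2|z|),
\end{equation}
so the integral converges at infinity. Since $\partial_y\sgn(xy)=2\delta(y)\sgn x$, and similarly for $\partial_x$, the velocity $U=v[1]$ of the cross is
\begin{equation}\label{U}
U_1=\ash\si-\frac3N\ash(N\si),\qquad U_2=-\ash\frac1\si+3\ash\frac1{N\si}.
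\end{equation}
By the formula for $\sinh3t$, the function $U_2$ vanishes only at
\[
\si_0=\frac2{N\sqrt{N-3}} .
\]
It is positive for $\si<\si_0$ and negative for $\si>\si_0$. The stream function of $U$ is $\Psi=yp(\si)$, where $p=U_1-\si U_2$ and $p'=-U_2$. Since $p(0+)=0$ and $p(\infty)=\infty$, the function $p$ has a unique positive zero $\si_1$, and $p'(\si_1)>0$. The flow comes in along the ray $\si=\si_1$. Near either axis it is directed outward, and its speed tends to infinity.

We have $u=U-v[d]$ in $Q$, and $u$ is tangent to the axes. Hence, for a decaying weight $\phi$,
\begin{equation}\label{bal}
\frac d{dt}\int_Qd\,\phi=F_\phi(d)+\int_Q\phi\,\cL\th,\qquad\text{where}\quad F_\phi(b)=\int_Qb\,(U-v[b])\cdot\nabla\phi .
\end{equation}
We call $F_\phi$ the flux. The mass of the deficit will be measured with the weight
\[
W(z)=(1+(r/R)^6)^{-1/2},
\]
where $R$ is large. There is $C_1$, depending only on $N$, such that
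\begin{equation}\label{crude}
\int_Q b\,|v[b']|\,|\nabla W|\le C_1\int_Qb\,|\nabla W|\qquad\text{whenever }0\le b'\le b\le1 .
\end{equation}
Indeed, $|\nabla W|$ is comparable on adjacent dyadic annuli. On a given annulus, the part of $b'$ lying in it or in its two neighbors is handled by the $L^2$ bound for $T$ and by $b^2\le b$. The rest of $b'$ produces a bounded velocity, by \eqref{tail}.

Fix a small $\varepsilon>0$ such that the cone $\cC=\{z\in Q:\varepsilon\le\si\le1/\varepsilon\}$ contains the ray $\si=\si_1$ and
\begin{equation}\label{out}
U\cdot z/r\ge C_1+\tfrac12(1+|U|)\qquad\text{in }Q\setminus\cC .
\end{equation}
Fix also $\varrho>0$ such that $B(z,10\varrho|z|)\subset Q$ for all $z\in\cC$.

\section{The collapse scenario}

The proof rests on two lemmas. The first says that a deficit of finite mass, whatever its shape, cannot remain near the origin.

\begin{lemma}\label{l1}
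If $N$ is large enough, there is $w\in C^1(\overline Q)$ with $|w|\le C\br z^{5/4}$ and $|\nabla w|\le C\br z^{1/4}$ such that
\[
F_w(b)\ge\int_Qb-\frac1{200}
\]
for every measurable $b$ with bounded support, $0\le b\le1$ and $\int_Qb\le2$.
\end{lemma}

The second says that a deficit of small density does not spoil the incoming fluid. Given $X>0$, call a point $z\in\cC$ \emph{$\eta$-clean} at time $t$ if the function $\xi\mapsto d(z+|z|\xi,t)$ on the disc $|\xi|<\varrho$ is at most $\eta$ and has $H^3$ norm at most $X$.

\begin{lemma}\label{l2}
There are $\tau,C_2\ge1$ and $X,\eta_*,\delta>0$, depending only on $N$, with the following property. Let $z\in\cC$, $r=|z|$ and $t\ge0$. Assume that $\nu(r)\le\delta$ and
\begin{equation}\label{dens}
\int_Qd(rz',t')\br{z'}^{-3}dz'\le\delta\qquad\text{for }\max(0,t-\tau r)\le t'\le t .
\end{equation}

{\rm(i)} There is a point $z_-\in\cC$, depending only on $z$, with $4r\le|z_-|\le C_2r$, such that if $t\ge\tau r$ and $z_-$ is $\eta$-clean at time $t-\tau r$ with $\eta\le\eta_*$, then $z$ is $(\eta+C_2\nu(r))$-clean at time $t$.

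{\rm(ii)} If $t<\tau r$ and $d(\cdot,0)=0$ on $[r/C_2,C_2r]^2$, then $z$ is $C_2\nu(r)$-clean at time $t$.
\end{lemma}

Let us derive Theorem \ref{t1} from the lemmas. In this section $C$ depends only on $N$.

\subsection*{Two inequalities for the flux}
Suppose that $0\le b\le1$, $\int_QbW\le1$, and $b=0$ on $\cC\cap\{r>\sqrt R\}$. Put $S=\int_Q b(1+|U|)|\nabla W|$. Since $|\nabla W|\le3r^5R^{-6}$, the disc $r\le\sqrt R$ contributes $O(R^{-5/2})$ to $S$. So \eqref{crude} and \eqref{out} give
\begin{equation}\label{FW}
F_W(b)\le-\tfrac12S+CR^{-5/2}.
\end{equation}

Let $\chi$ be a standard cutoff, equal to $1$ for $r\le2R$ and to $0$ for $r\ge3R$. Write $b=b_1+b_2$ with $b_1=b\,1_{r\le R}$. Then $\int b_1\le2$, and
\[
F_{\chi w}(b)=F_w(b_1)-\int b_1v[b_2]\cdot\nabla w+\int b_2(U-v[b])\cdot\nabla(\chi w).
\]
For $r\ge R/2$ we have $|\nabla(\chi w)|\le CR^{5/4}|\nabla W|$. By \eqref{crude}, this region contributes at most $CR^{5/4}S$ to the last two integrals. For $r\le R/2$, \eqref{tail} gives $|v[b_2]|\le CR\int b_2r^{-3}\le CR^{-2}$. Set $Z=\chi w-C_3R^{5/4}W$ with a large constant $C_3$. By Lemma \ref{l1} and \eqref{FW},
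\begin{equation}\label{FZ}
F_Z(b)\ge\int_{r\le R}b-\frac1{200}-\frac CR,\qquad |Z|\le CR^{5/4}W .
\end{equation}

\subsection*{Two error terms}
Let $\phi$ be $W$ or $Z$, so that $|\nabla\phi|\le C_R\br z^{-4}$. Suppose that $d=b+e$ with $b,e\ge0$. Then
\begin{equation}\label{err1}
|F_\phi(d)-F_\phi(b)|=\Big|\int_Q(eu-b\,v[e])\cdot\nabla\phi\Big|\le C_R\Delta^{1/2},\qquad\Delta=\int_Qe\br z^{-3}.
\end{equation}
To see this, sum over dyadic annuli. By the $L^2$ bound for $T$ and \eqref{tail}, the norms of $u$ and $v[e]$ in $L^2(r\le2^i)$ are $O(2^i)$ and $O(4^i\Delta^{1/2})$, respectively.

Next, the odd extension of $\phi$ is integrable and has bounded variation. So, for the solution rescaled by any $\ell\le1$, the symmetric form of $\cL$ and \eqref{ass} give
\begin{equation}\label{err2}
\Big|\int_Q\phi\,\cL\th\Big|\le C_R\Big(\nu(\ell)+\int_0^\ell\nu(\rho)\min(1,G\rho)\frac{d\rho}\rho\Big)\le 2C_Rc_0 .
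\end{equation}

\subsection*{The induction}
Put $\ell_j=2^{-j}$ and $m_j(t)=\int_Qd(\ell_jz,t)W(z)\,dz$. We choose, in this order, a large $R$, a large integer $j_*$, a small $r_0$, large integers $j_1$ and $j_0$, and small $h_0$ and $c_0$. None of them depends on $\mu$ or $G$. For $j_*\le j\le j_0$ set $t_j=0$. For these $j$ we have
\[
m_j(0)\le CR^3\ell_{j_*}+CRh_0/\ell_{j_0}\le0.8 .
\]

Let $k\ge j_0$, and suppose that we have times $t_{j_0}<\dots<t_k$ such that
\begin{gather*}
\tfrac12R^2\ell_j\le t_{j+1}-t_j\le R^2\ell_j\quad(j_0\le j<k),\qquad \sqrt R\,\ell_k\ge\frac1{4G},\\
m_j(t_j)\le0.8\quad\text{and}\quad m_j\le0.9\text{ on }[t_j,t_k]\qquad(j_*\le j\le k).
\end{gather*}
This holds for $k=j_0$, because $G\ge1/h_0$. We shall show that it then holds for $k+1$. Since $\ell_k\to0$, this is the desired contradiction.

Let $t^*\le t_k+R^2\ell_k$ be the largest time such that $m_j\le1$ on $[t_j,t^*]$ for all $j_*\le j\le k$. Note that $t^*-t_j\le2R^2\ell_j$ and $t^*\le2R^2\ell_{j_0}<\frac12$. For $t\le t^*$, let $\ell(t)=\ell_j$, where $j\le k$ is the largest index with $t_j\le t$. We claim that
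\begin{equation}\label{clean}
\text{every }z\in\cC\text{ with }\sqrt R\,\ell(t)\le|z|\le r_0\text{ is }C_2I(1/|z|)\text{-clean at time }t\le t^*.
\end{equation}
Here $C_2I(1/|z|)\le C_2I(4G)\le2C_2c_0\le\min(\eta_*,\frac12)$.

We first check \eqref{dens} for such a point. Let $t-\tau r\le t'\le t$ and $t'\ge0$. Either $\ell(t')\le2\ell(t)$, or a whole step of length at least $R^2\ell(t')/4$ lies between $t'$ and $t$. In both cases $\ell(t')\le2r/\sqrt R$. Given $r\le\rho\le R\ell_{j_*}$, let $\ell_j$ be the smallest dyadic number that is at least $\max(\ell(t'),\rho/R)$. Then $m_j(t')\le1$ gives
\[
\int_{Q\cap B(0,\rho)}d(\cdot,t')\le2\ell_j^2\le8\rho^2/R .
\]
So the integral in \eqref{dens} is at most $C/R+Cr_0/(R\ell_{j_*})\le\delta$.

Now \eqref{clean} follows from Lemma \ref{l2} by induction over time intervals of length $\tau\sqrt R\,\ell_k$. Part (ii) applies because $h_0$ and $r_0$ are small. In part (i) we have $r\le t\le2R^2\ell_{j_0}$, so $\sqrt R\,\ell(t-\tau r)\le|z_-|\le r_0$. In both parts we use $I(1/r)-I(1/(4r))\ge\nu(r)$.

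Let $j_1\le j\le k$ and $t\in[t_j,t^*]$, and rescale space and time by $\ell_j$. Let $b$ equal $d$ at the points with $r\le r_0/\ell_j$ that lie outside $\cC\cap\{r>\sqrt R\}$, and let $b=0$ elsewhere. By \eqref{clean}, the remainder $e=d-b$ has $\Delta\le C(c_0+\ell_{j_1}/r_0)$. We may therefore assume that the errors \eqref{err1} and \eqref{err2}, as well as $\int_{r\le R}e$, are at most $R^{-3}$. By \eqref{bal} and \eqref{FW}, $m_j$ grows by at most $CR^2R^{-5/2}\le0.1$ on $[t_j,t^*]$.

For $j_*\le j<j_1$, the trivial bound $|F_W(d)|\le C_R$ and \eqref{err2} show that $m_j$ grows by at most $C_R\ell_{j_0}/\ell_{j_1}\le0.1$. Thus all the $m_j$ stay below $0.9$, and $t^*=t_k+R^2\ell_k$.

Now rescale by $\ell_k$, and integrate \eqref{bal} with $\phi=Z$ over the second half of $[t_k,t^*]$. This half has rescaled length $R^2/2$, while $|\int_Qd\,Z|\le CR^{5/4}$. By \eqref{FZ}, it contains a time $t_{k+1}$ at which $\int_{r\le R}d\le\frac1{50}$. Since $W(2z)\le\sqrt{2/65}\,W(z)$ for $r\ge R$,
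\[
m_{k+1}(t_{k+1})=4\int_Qd(z)W(2z)\,dz\le4\Big(\frac1{50}+\sqrt{\frac2{65}}\Big)<0.8 .
\]
Finally, \eqref{clean} provides a point at distance $\sqrt R\,\ell_k$ from the origin where $\th\ge\frac12$. As $\th$ vanishes at the origin, $\sqrt R\,\ell_{k+1}\ge1/(4G)$. This completes the induction. It remains to prove the two lemmas.

\section{The explicit formula for the weight}

In this and the next four sections we prove Lemma \ref{l1}. Up to a constant factor, the weight is
\[
w=Bx+x\,g(z)+\frac{\ka\si_0}{1+\ka}\,y^{1+\ka},\qquad g=\br{Ax,y}^\ka-2\br z^\ka .
\]
The first term is suggested by the monotonicity of the center of mass in a quadrant, which Iftimie, Sideris and Gamblin \cite{ISG} used for the Euler equation. The other two take care of the region near the $y$-axis, where $U_2$ changes sign.

We shall choose, in this order, a small $\ka\le\frac14$, a large $A$, a small $\lambda$, and large $r_1$, $B$, $r_2$ and $N$. Until the end of the proof, $c$ and $C$ are absolute constants, and $C_A$ depends only on $\ka$ and $A$. Put
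\[
f=g+xg_x=w_x-B,\qquad\varphi=w_y=xg_y+\ka\si_0y^\ka,\qquad q=\frac x{\br z},\qquad\Phi=\ka(q+\si_0)\br z^\ka .
\]
Direct differentiation, with $\br{Ax,y}\ge\br z$, gives
\begin{gather}
|\varphi|+x|\varphi_x|+y|\varphi_y|\le C\Phi,\qquad|f_y|\le C\ka\br z^{\ka-1},\qquad|f_x|\le C_Ax\br z^{\ka-2},\label{der}\\
g\ge-\br z^\ka,\qquad xg_x\ge-2\ka\br z^\ka,\qquad g_y\le-\ka y\br z^{\ka-2}.\label{sign}
\end{gather}

Let $b$ be as in Lemma \ref{l1}. Then $v[b]=v^1-3v^N$, where $v^n=\nabla^\perp\psi^n$ and
\begin{gather*}
\psi^n(z)=\int_Q\big[H(x,x',y-y')-H(x,x',y+y')\big]b(z')\,dz',\\
H(x,x',h)=k_n(x-x',h)-k_n(x+x',h).
\end{gather*}
We need bounds for $\int b\,v^n\cdot\nabla w$ that are uniform in $n$ and become small at the $y$-axis. To get them, we symmetrize in $z,z'$ and charge each pair to the point that is farther from that axis.

\section{Estimate of the flux: the vertical velocity}

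Let $\Pi(a)=\partial_ak_n(a,y-y')-\partial_ak_n(a,y+y')$. It is odd in $a$, has constant sign for $a>0$, and is symmetric in $y,y'$. Symmetrizing, we get
\begin{multline}\label{sym}
\Big|\int b\,v_2^n\varphi\Big|\le\int_Qb(z)\int_{x'<x}\Big[|\Pi(x-x')|\,|\varphi(z)-\varphi(z')|\\
+|\Pi(x+x')|\,|\varphi(z)+\varphi(z')|\Big]dz'\,dz .
\end{multline}
Independently of $n$,
\begin{equation}\label{Pi}
\int_0^\infty|\Pi(a)|\,da=\frac{\min(y,y')}{2|y^2-y'^2|},\qquad\int_0^\infty|\Pi(a)|\,dy'\le\frac1{2|a|}.
\end{equation}
The function $\Phi$ increases in $x$, and $\Phi(x,y')\le\Phi(z)\max(y/y',(y'/y)^\ka)$. Hence, by \eqref{der} and the first formula in \eqref{Pi}, the region $y'\notin[y/2,2y]$ contributes at most $C\Phi(z)$ to the inner integral in \eqref{sym}. For $y'\in[y/2,2y]$ we have
\[
|\varphi(z)-\varphi(z')|\le C\Phi(z)\Big(\frac{|y-y'|}y+\frac{x-x'}x\Big),\qquad|\varphi(z)+\varphi(z')|\le C\Phi(z).
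\]
We use the first formula in \eqref{Pi} for the term with $|y-y'|$, and the second for the other two terms. The result is
\begin{equation}\label{vert}
\Big|\int b\,v_2^n\varphi\Big|\le C\int b\,\Phi .
\end{equation}

\section{Estimate of the flux: the horizontal velocity}

Let $\Gamma(h)=-\partial_hH(x,x',h)$. It is odd in $h$, positive for $h>0$, and symmetric in $x,x'$. We have
\[
v_1^n(z)=\int_Q\Gamma(y+y')b(z')\,dz'-\int_Q\Gamma(y-y')b(z')\,dz' .
\]
Since $0\le b\le1$, the first integral lies between $0$ and
\begin{equation}\label{half}
\int_0^\infty H(x,x',y)\,dx'=\int_{-x}^xk_n(a,y)\,da=\frac{a_n}2,\qquad\text{where }a_n=\frac{\ash(n\si)}n .
\end{equation}
Recall that $U_1=a_1-3a_N$. So these integrals cancel at most half of each term of $U_1$.

The second integral has an antisymmetric kernel. Its contribution to $\int b\,v_1^nw_x$ is therefore at most $\int b\,\Sigma$ in absolute value, where
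\[
\Sigma(z)=\int_{x'<x}b(z')\,|\Gamma(h)|\,|f(z)-f(z')|\,dz',\qquad h=y-y' .
\]
For $x'<x$ we have $|\Gamma(h)|\le|\partial_hk_n(x-x',h)|$ and $|\Gamma(h)|\le Cn^2x^2h^{-4}$. Thus
\[
\gamma(h):=\int_0^x|\Gamma(h)|\,dx'\le C\min\Big(\frac1{n|h|},\frac{n^2x^3}{h^4}\Big)\le\frac{Cx}{h^2},
\]
and also
\[
\int_\R|h|\gamma(h)\,dh\le Cx,\qquad\int_\R|\Gamma(h)|\,dh\le\frac1{2n(x-x')} .
\]
By \eqref{der}, $|f(z)-f(z')|\le D_1+D_2$ with
\[
D_1=C\ka\Big|\int_{y'}^y\br{x,t}^{\ka-1}dt\Big|,\qquad D_2=C_Ax\br{x,y'}^{\ka-2}(x-x').
\]

Consider first the region $\br{x,y'}\ge\br z/2$. There $D_1\le C\ka\br z^{\ka-1}|h|$, which contributes at most $C\ka q\br z^\ka$ to $\Sigma$. The integral of $b(z')|\Gamma(h)|(x-x')$ is at most $x/N$ if $n=N$. If $n=1$, it is at most $\int b(z')|z-z'|^{-1}dz'\le C$, because $b\le1$ and $\int b\le2$. So $D_2$ contributes at most $C_Aq\br z^\ka(\br z^{-1}+N^{-1})$.

In the remaining region, $y'<y$, and both $y$ and $h$ are comparable to $\br z$. There $D_1\le C\ka y^\ka\log(y/y')$ and $\gamma(h)\le Cx/y^2$, so $D_1$ again contributes at most $C\ka q\br z^\ka$. For $n=N$ we use $D_2\le C_Ax\br{x,y'}^{\ka-1}$ and $\gamma(h)\le C/(Ny)$, and get $C_Aq\br z^\ka/N$. For $n=1$ we use $D_2\le C_A\br z^\ka$, $|\Gamma|\le Cx^2y^{-4}$ and $\int b\le2$, and get $C_Aq\br z^{\ka-1}$.

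Together with \eqref{vert} and \eqref{half}, this proves that
\begin{equation}\label{main}
F_w(b)\ge\int_Qb\,\big[B(\tfrac12a_1-3a_N)+E_0-E_1\big],
\end{equation}
where, for some functions $\vartheta_1,\vartheta_N$ with values in $[\frac12,1]$,
\[
E_0=(\vartheta_1a_1-3\vartheta_Na_N)f+U_2\varphi,\qquad E_1=C\Phi+C_Aq\br z^\ka\big(\br z^{-1}+N^{-1}\big).
\]
What is left is a pointwise inequality. Note that $q\le a_1\le\si$ and $a_N\le a_1$.

\section{Checking the inequality: case $r\ge r_1$}

We claim that, with an absolute constant $c>0$,
\begin{equation}\label{E0}
E_0\ge c\big(a_1+\ka\si_0\log\tfrac1\ka\big)\br z^\ka\qquad\text{for }r\ge r_1 .
\end{equation}

Let first $\si\ge\lambda$. As $N\to\infty$, uniformly in this region,
\[
E_0=\vartheta_1a_1f-xg_y\ash\tfrac1\si+o(1)\,a_1\br z^\ka .
\]
By \eqref{sign}, $f\ge-2\br z^\ka$, and $-xg_y\ge\frac14\ka\si\br z^\ka$ when $\si\le1\le r$. So the first two terms add up to at least $a_1\br z^\ka$ if $\si\le e^{-12/\ka}$. Choose $A$ so large that $f\ge2\br z^\ka$ for $\si\ge e^{-12/\ka}$ and $r\ge1$. Then the same bound holds for these $\si$ as well. Since $\si_0\to0$ as $N\to\infty$, \eqref{E0} follows in this region.

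Let now $\si\le\lambda$. If $\lambda$ is small and $r_1$ is large, then $f$ and $g_y$ are within one percent of $-y^\ka$ and $-\ka y^{\ka-1}$. For $\si\le1/N$, the derivative of $U_2$ with respect to $\log\frac1\si$ lies in $[1,3]$, so
\begin{equation}\label{U2}
|\log(\si_0/\si)|\le|U_2|\le3|\log(\si_0/\si)|\qquad(\si\le1/N).
\end{equation}
Recall that $U_2$ has the sign of $\si_0-\si$. Considering $\si\in[\si_0/2,2\si_0]$ separately, we obtain
\[
y^{-\ka}U_2\varphi\ge\tfrac\ka2|\si_0-\si|\,|U_2|-\tfrac1{100}\si .
\]

If $1/N\le\si\le\lambda$, then $|U_2|\ge\log\frac1\lambda-3$, $|\si_0-\si|\ge\si/2$, and the first term of $E_0$ is at least $-2\si y^\ka$. Hence $E_0\ge\si y^\ka$ for small $\lambda$, which gives \eqref{E0}.

If $\si\le1/N$, then $a_N\ge\si\ash1>0.88\,\si$. The first term of $E_0$ is now at least $(\frac32a_N-a_1)|f|\ge0.3\,\si y^\ka$. Therefore
\[
y^{-\ka}E_0\ge\tfrac14\si+\tfrac\ka2|\si_0-\si|\,|U_2| .
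\]
For $\si\ge\sqrt\ka\,\si_0$, the first term alone gives \eqref{E0}. For $\si\le\sqrt\ka\,\si_0$, the second term is at least $\frac18\ka\si_0\log\frac1\ka$, by \eqref{U2}. This proves \eqref{E0}.

The constant $c$ in \eqref{E0} and the constant $C$ in $E_1$ are absolute. So, if $\ka$ was chosen small enough, and $r_1$ and $N$ large enough,
\begin{equation}\label{far}
E_0-E_1\ge\tfrac c2a_1\br z^\ka+\ka\si_0\qquad\text{for }r\ge r_1 .
\end{equation}

\section{Checking the inequality: the remaining cases}

In this section $C'$ may depend on all the parameters chosen so far, but not on $N$.

Let $\si\ge100/N$. Then $a_N\le a_1/12$, so the first term in \eqref{main} is at least $Ba_1/4$. If also $r\le r_1$, then $U_2xg_y\ge0$ and $\si_0(1+|U_2|)\le C\si_0\log N\le a_1$. Hence $E_0-E_1\ge-C'a_1$ there, with $C'$ independent of $B$. Choosing $B$ large and using \eqref{far}, we see that the bracket in \eqref{main} is at least $\ka\si_0$ whenever $\si\ge100/N$.

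Let $\si\le100/N$. The first term in \eqref{main} is at least $-3Ba_1$. By \eqref{far}, the bracket is still at least $\ka\si_0$ if $r\ge r_2$ and $r_2$ is large. On the thin sector $\{r\le r_2,\ \si\le100/N\}$, the bracket minus $\ka\si_0$ is at least $-C'(\si+\si_0)(1+|\log\si|)$. The integral of this function over the sector is $O(N^{-2}\log N)$. We conclude that
\[
F_w(b)\ge\ka\si_0\int_Qb-C'N^{-2}\log N .
\]
Since $\si_0\ge2N^{-3/2}$, the weight $w/(\ka\si_0)$ satisfies Lemma \ref{l1} for all large $N$. \qed

\section{The incoming fluid stays clean}

Here we prove Lemma \ref{l2}. A singular integral of a small bounded function need not be small pointwise, so rough pieces of fluid could in principle travel upstream. We exclude this with a singular moving weight. As in the confinement estimates for vorticity of one sign \cite{M,ISG}, the oddness of $K$ and the positivity of $d$ are essential.

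Rescale so that the given point, now called $z_0$, has $|z_0|=1$, and write $\nu$ for $\nu(r)$. Shift time so that the interval in \eqref{dens} is $[-\tau',0]$, where $\tau'\le\tau$.

\subsection*{The backward flow}
Let $Y_t$ be the flow of $U$, and let $\cK$ be the closed $5\varrho$-neighborhood of $\cC\cap\{|z|=1\}$. Along a backward trajectory,
\[
\dot\si=-p(\si)/y,\qquad\dot y=p'(\si),\qquad yp(\si)=\text{const}.
\]
So the backward trajectories from $\cK$ stay away from the axes, and $\si$ tends monotonically to $\si_1$. Moreover $y\asymp t$ as $t\to\infty$, uniformly on $\cK$.

Near the ray $\si=\si_1$ we can use $(y,\Psi)$ as coordinates. The motion becomes $\dot y=\Upsilon(\Psi/y)$, with $\Upsilon$ smooth and positive. The derivatives of the travel time $\int dy/\Upsilon(\Psi/y)$ with respect to $(y,\Psi)$ are $O(\log y)$, and its $y$-derivative is bounded below. Hence the derivatives of $Y_{-t}$ of orders $1,2,3$ on $\cK$ grow at most like a power of $\log t$.

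Put $z_-=Y_{-\tau}z_0$. For large $\tau$ it lies in $\cC$ and $|z_-|\ge4$. Let $\chi_1$ be a cutoff, equal to $1$ on $B(z_0,3\varrho)$ and supported in $B(z_0,4\varrho)$, and set
\[
\tilde g_0(\zeta)=\chi_1(\zeta)\,d(Y_{-\tau'}\zeta,-\tau').
\]
In case (i), $\tilde g_0/\chi_1$ is the function in the definition of a clean point, composed with the map $\zeta\mapsto(Y_{-\tau}\zeta-z_-)/|z_-|$. This map has derivatives $O(\tau^{-9/10})$ and Jacobian comparable to $\tau^{-2}$. We use $H^3\subset W^{1,\infty}$ for the first derivatives of the outer function, and a change of variables for the higher ones. This gives
\[
\|\tilde g_0\|_{H^3}\le C(\eta+X\tau^{-4/5}),
\]
with $C$ independent of $\tau$ and $X$. Fix $\tau$ so that $C\tau^{-4/5}\le\frac14$, and put $\eta_*=X/(4C)$, where $X$ will be chosen below. Then
\[
\|\tilde g_0\|_{H^3}\le X/2,\qquad\|\tilde g_0\|_\infty\le\eta .
\]
Take $C_2$ so large that the compact set $\cT=\bigcup_{-\tau\le t\le0}Y_t\cK$ lies in $[1/C_2,C_2]^2$. In case (ii) we then have $\tilde g_0=0$, and we set $\eta=0$. From now on, constants may depend on $\tau$.

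\subsection*{A smooth part and a rough part}
Cutting off $\Psi$ away from $\cT$, we may regard $U$ as a smooth, compactly supported, divergence free field on $\R^2$. Let $\chi\in C_c^\infty(Q)$, $0\le\chi\le1$, be equal to $1$ near $\cT$. Near $\cT$,
\[
u=U+v_0-T(\chi d),\qquad(\partial_t+u\cdot\nabla+\cL)(\chi d)=h,
\]
where $v_0=T(\chi d)-v[d]$ and $h=\cL(\th-1+\chi d)$. Both are generated by bounded functions that vanish near $\cT$. After multiplying them by a further cutoff, we have, by \eqref{tail} and \eqref{dens},
\[
\|v_0\|_{H^3}\le C\delta,\qquad\|h\|_{H^3}\le C\nu,\qquad\|\chi d\|_2\le C\sqrt\delta .
\]

For $0<\epsilon<1$ define
\[
a(Y_t\zeta,t)=\frac{|\zeta-z_0|^2}{\varrho^2}-1+\frac t\tau,\qquad\bar a=\sqrt{a^2+\epsilon^2},\qquad\rho=\frac{a+\bar a}2 .
\]
No constant below depends on $\epsilon$. Note that $(\partial_t+U\cdot\nabla)a=1/\tau$, that $d\rho/da=\rho/\bar a\le1$, and that $\{a\le9\}\subset\cT$.

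Let $\beta(z,z')$ be a standard radial cutoff in $z$, centered at $z'$ and equal to $1$ near $z'$, of radius $c\min(\rho(z'),1)$. For small $c$, each of $\rho$ and $\bar a$ is comparable to a constant on a ball four times as large. Split $T=T_0+T_1$, where $T_0$ has kernel $K(z-z')\beta(z,z')$. Let $J_1$ be the operator with kernel $J(z-z')(1-\beta(z,z'))$. Differentiating the kernels, we find
\begin{equation}\label{smooth}
\|T_1f\|_{H^3}\le C\mathcal N(f),\qquad\|J_1f\|_{H^3}\le C\nu\mathcal N(f),\qquad\mathcal N(f)=\|f\|_2+\int_{a\le5}|f|\rho^{-5}.
\end{equation}
On each of the balls just described, $T_0$ differs from a localized $T$ by a kernel of size $O(\min(\rho,1)^{-2})$. So $T_0$ is bounded in $L^2$ with any weight that is comparable to a constant on each ball.

We write $\chi d=g+f$, where $g$ solves on $\R^2$
\begin{equation}\label{g}
g_t+(U+V)\cdot\nabla g+\cL g=h+J_1f,\qquad V=v_0-Tg-T_1f,
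\end{equation}
with $g(Y_{-\tau'}\zeta,-\tau')=\tilde g_0(\zeta)$. For fixed $\epsilon$, this is an SQG-type equation with smoothing extra terms. It is solvable as long as $\|g\|_{H^3}$ stays bounded. Near $\cT$ we have $u=U+V-T_0f$ and
\begin{equation}\label{f}
f_t+u\cdot\nabla f+\cL f+J_1f=T_0f\cdot\nabla g .
\end{equation}

Let $\chi_2(a)$ be a nonincreasing cutoff, equal to $1$ for $a\le6$ and to $0$ for $a\ge7$. For a small $\lambda>0$ put
\[
\Omega=\chi_2(a)\rho^{-10},\qquad\Theta(f)=\sqrt{f^2+\lambda^2}-\lambda,\qquad E(t)=\int\Theta(f)\,\Omega .
\]
Initially $f=0$ on $\{a\le7\}$, so $E(-\tau')=0$. Let $\tilde g(\zeta,t)=g(Y_t\zeta,t)$. We shall choose $\lambda$ small, then $X$ small, and set $\delta=X^2$. We claim that the bounds
\begin{equation}\label{boot}
\|\tilde g\|_{H^3}\le X,\qquad E\le\sqrt X
\end{equation}
persist up to $t=0$. While they hold, $\|f\|_2\le CX$. Also $-\lambda\le f\le3$, since $\chi d\ge0$. In this range
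\begin{equation}\label{Th}
f^2+\Theta^2\le C\Theta,\qquad(f-\Theta)^2\le C\lambda\Theta,\qquad\Theta'^2\le C\Theta/\lambda .
\end{equation}

\subsection*{Estimate of the smooth part}
By \eqref{Th} and the Cauchy--Schwarz inequality, $\mathcal N(f)\le CX^{1/4}$. So $\|V\|_{H^3}\le CX^{1/4}$ by \eqref{smooth}, and the right side of \eqref{g} is $O(\nu)$ in $H^3$.

The derivatives in $\zeta$ of order at most $3$ are differential operators in $z$ with smooth coefficients, constant near infinity. Their commutators with $\cL$ map $H^3$ to $L^2$ with norm $O(\nu)$. Indeed, the commutator of $\Lambda^s$ with such a coefficient is bounded in $L^2$, uniformly in $0<s\le1$. Since $Y_t$ preserves area and $\cL\ge0$, the usual energy estimate gives
\[
\frac d{dt}\|\tilde g\|_{H^3}\le CX^{1/4}\|\tilde g\|_{H^3}+C\nu .
\]
Hence $\|\tilde g\|_{H^3}\le\frac34X$. The maximum principle also gives $\|g\|_\infty\le\eta+C\nu$.

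\subsection*{Estimate of the rough part}
Put $D=\int\Theta\,\Omega/\bar a$. We have $|\nabla^i\Omega|\le C\rho^{-10}\bar a^{-i}$ for $i=1,2$. Below, $\rho^{-10}$ can be replaced by $\Omega$ at the cost of $C\int_{6\le a\le9}\Theta\le CX$. By \eqref{f},
\[
E'=\int\Theta\,\big(\Omega_t+(U+V)\cdot\nabla\Omega\big)-\int\Theta\,T_0f\cdot\nabla\Omega-\int\Omega\,\Theta'(\cL f+J_1f)+\int\Omega\,\Theta'\,T_0f\cdot\nabla g .
\]
The first term is at most $-10D/\tau+CX^{1/4}D+CX$. The last is at most $C\lambda^{-1/2}(E+X)$, by \eqref{Th} and the weighted bound for $T_0$.

In the second term, write $f=\Theta+(f-\Theta)$. By the same two facts, $f-\Theta$ contributes at most $C\sqrt\lambda\,(D+X)$. In $\int\Theta\,T_0\Theta\cdot\nabla\Omega$ we symmetrize, using that $K$ is odd. The resulting kernel is at most $C\rho^{-11}\bar a^{-1}|z-z'|^{-1}$, and it is supported where $z'$ lies in a ball about $z$ on which $\rho$ is comparable to $\rho(z)$. On that ball $\int\Theta\le C(E+X)\rho^{10}$ and $\Theta\le3$. Therefore
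\[
\int\Theta(f(z'))\,|z-z'|^{-1}dz'\le C(E+X)^{1/2}\rho^5,
\]
and this part is at most $CX^{1/4}(D+X)$.

For the third term, note that
\[
(\cL f+J_1f)(z)=\int\big[f(z)-\beta(z,z')f(z')\big]J(z-z')\,dz' .
\]
By convexity, $\Theta'(f(z))[f(z)-\beta f(z')]\ge\Theta(f(z))-\beta\,\Theta(f(z'))$. So the third term is at most
\[
\int\Theta(f(z'))\ \text{p.v.}\!\int\beta(z,z')\big[\Omega(z)-\Omega(z')\big]J(z-z')\,dz\,dz'\le C\nu(D+X).
\]
Here we used Taylor's formula, the radial symmetry of $\beta$, and $\rho\le\bar a$.

For small $\lambda$ and $X$, all the multiples of $D$ are absorbed by $-10D/\tau$. Thus $E'\le C_\lambda(E+X)$, and $E\le C_\lambda X\le\frac12\sqrt X$. This proves \eqref{boot} on $[-\tau',0]$.

At $t=0$ we have $g=\tilde g$, and $\rho\le\epsilon$ on $B(z_0,\varrho)$. Hence $\|d-g\|^2_{L^2(B(z_0,\varrho))}\le C\epsilon^{10}$. Letting $\epsilon\to0$, we find that on this disc $d\le\eta+C\nu$ and $\|d\|_{H^3}\le X$. This proves Lemma \ref{l2}, and with it Theorem \ref{t1}. \qed

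\section{Concluding remarks}

For the SQG law, the flow of the cross goes out along one axis and comes in along the other. The layer of deficit next to the incoming axis is carried to the origin, and \eqref{out} fails. The term $-3\Lambda_N^{-1}$ reverses this flow in a sector of angle about $N^{-3/2}$. We do not know how to dispense with it.

Equation \eqref{eq} has the scaling, the translation invariance, the $L^p$ maximum principles and the commutator structure of SQG. When $\cL=0$, it also conserves the Hamiltonian $\int\th(\Lambda^{-1}-3\Lambda_N^{-1})\th$. It lacks rotation invariance, and this Hamiltonian is not positive. Any proof of global regularity for SQG beyond the range of \cite{DKSV}, or of a subexponential gradient bound in the critical case, must use a property of this kind.

\section{Appendix}

Here we prove the positive statements of Theorem \ref{t2}, following \cite{KNV,DKSV}. The idea of absorbing the near part of the velocity into the dissipation goes back to \cite{K}.

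Assume that $I(\infty)=\infty$, and put $m(\xi)=\int_{[3/4,1]}\xi^{-s}d\mu(s)$. Then $\int_0^1m=\infty$ and $J(h)\ge c\,m(|h|)|h|^{-2}$. The function $\xi^{3/4}m(\xi)$ is nonincreasing, and $\xi m(\xi)$ is nondecreasing. For $\delta>0$ and a small $\gamma=\gamma(N)$, define a concave $C^1$ function $\om$ by
\[
\om(\xi)=4\gamma m(\delta)\Big(\xi-\frac{\xi^{3/2}}{2\sqrt\delta}\Big)\quad(\xi\le\delta),\qquad\om'(\xi)=\gamma m(\xi)\quad(\xi\ge\delta).
\]
Let $M=1+\|\th(0)\|_\infty$ and $\xi_0=2M/\|\nabla\th(0)\|_\infty$, and choose $\delta$ so that $\gamma\int_\delta^{\xi_0}m=2M$. By concavity, $\th(0)$ strictly obeys the modulus of continuity $\om$. If $\om$ is preserved, then $\|\nabla\th\|_\infty\le4\gamma m(\delta)$ for all times, and the solution is global. For $\cL=\Lambda$ this bound equals $4\gamma e^{2M/\gamma}/\xi_0$, which gives the upper bound in (a).

By the breakthrough argument of \cite[Section 3]{KNV}, it suffices to consider a time at which $\th$ has modulus $\om$ and $\th(z)-\th(z')=\om(\xi)$, $\xi=|z-z'|>0$, and to show that
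\begin{equation}\label{goal}
\om'(\xi)\,|u(z)-u(z')|<\cD:=\cL\th(z)-\cL\th(z').
\end{equation}
We have $\cD=\int\Xi(h)J(h)\,dh$, where $\Xi(h)=\om(\xi)-\th(z-h)+\th(z'-h)\ge0$. The part $|h|\le2\xi$ of the singular integral for $u(z)-u(z')$ is at most $C\int_{|h|\le2\xi}\Xi(h)|h|^{-2}dh\le C\cD/m(\xi)$. The remaining part is at most $C\xi\int_\xi^\infty\om(\eta)\eta^{-2}d\eta$, as in the appendix of \cite{KNV}. Since $\om'\le4\gamma m$, the left side of \eqref{goal} is at most
\[
C\gamma\cD+C\mathcal R,\qquad\mathcal R=\om'(\xi)\,\xi\int_\xi^\infty\frac{\om(\eta)}{\eta^2}\,d\eta .
\]

The dissipation estimate of \cite[Section 2]{DKSV} states that, at such a pair of points,
\begin{multline*}
\cD\ge c\int_0^{\xi/2}\big[2\om(\xi)-\om(\xi+2\eta)-\om(\xi-2\eta)\big]\frac{m(2\eta)}\eta\,d\eta\\
+c\int_{\xi/2}^\infty\big[2\om(\xi)-\om(2\eta+\xi)+\om(2\eta-\xi)\big]\frac{m(2\eta)}\eta\,d\eta .
\end{multline*}
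Both brackets are nonnegative. For $\xi\le\delta$, the first integral gives
\[
\cD\ge c\xi^2|\om''(\xi)|m(\xi)\ge c\gamma m(\delta)^2\xi\,(\delta/\xi)^{1/4},
\]
while $\mathcal R\le C\gamma^2m(\delta)^2\xi(1+\log\frac\delta\xi)$. For $\xi\ge\delta$ and $\eta\ge2\xi$, we have $\om(2\eta+\xi)-\om(2\eta-\xi)\le2\xi\om'(3\xi)\le\om(\xi)$. So the second integral gives $\cD\ge c\,\om(\xi)m(\xi)$, while $\mathcal R\le C\gamma\om(\xi)m(\xi)$. In both cases $\cD>0$ and $\mathcal R\le C\gamma\cD$. Thus \eqref{goal} holds for small $\gamma$. \qed

\end{document}
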